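\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\Pix}{\mathrm{Pix}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Unstable relations in graph cohomology and the Faber--Zagier conjecture in high dimensions}
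\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the relations between the Miller--Morita--Mumford classes of fibrations with fibre $\#^g S^m\times S^m$, for every genus $g\geq 2$ and every odd $m\geq 3$. They are exactly the Faber--Zagier relations, and on fibre powers exactly Pixton's relations. The main step is to derive all of these from a single Pfaffian identity. This also describes, with no bound on the weight, an algebra of the kind that Brun--Willwacher and Felder--Naef--Willwacher obtain as stable graph cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an odd integer $m\geq 1$ and a genus $g\geq 2$. This paper is about characteristic classes of families of the manifold
\[
W_g=\#^g S^m\times S^m .
\]
Write $H=H^\bullet(W_g)=\Q 1\oplus V\oplus \Q\omega$ with $V=H^m(W_g)$. Let $(-,-)$ be the Poincar\'e duality pairing and $\sum_i e_i\otimes e^i$ the diagonal element.

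Brun and Willwacher \cite{BW} in odd dimensions, and Felder, Naef and Willwacher \cite{FNW} in even dimensions, compute the Chevalley--Eilenberg cohomology of the graph complexes attached to such highly connected manifolds when the genus is large compared to the weight. The answer is the algebra generated by decorated one-vertex graphs, modulo the differentials of the graphs with one edge. The bound on the genus allows them to treat the classical invariants as linearly independent. We determine what happens to this algebra when the bound is dropped. We work in even dimension, where its invariants are the Miller--Morita--Mumford classes, and with the closed manifold.

Let $A_g$ be the graded commutative algebra with generators $S_{abc}$ of degree $|a|+|b|+|c|-2m$, which are trilinear and graded symmetric in $a,b,c\in H$, and with relations
\begin{equation}\label{equ:Ag}
S_{1ab}=(a,b),\qquad \sum_i S_{abe_i}S_{e^icd}\ \text{ is graded symmetric in $a,b,c,d$},\qquad \sum_i S_{e_ie^ih}=0\ \text{ for $h\in V$}.
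\end{equation}
The first two relations say that $A_g\otimes H$ is a commutative Frobenius algebra over $A_g$ with $\int abc=S_{abc}$. The third is a normalisation. The group $\Sp=\Sp(V)$ acts on $A_g$.

To describe $A_g$ we use the formal tautological ring $T_k$ of the $k$-th fibre power of a family, see section \ref{sec:T}. It is generated by $\kappa_1,\kappa_2,\dots$, by classes $\psi_1,\dots,\psi_k$ and by diagonals $\Delta_{ij}$, and $T_0=\Q[\kappa_1,\kappa_2,\dots]$. We put $\kappa_0=2g-2$. A \emph{tautological ideal} is a system of ideals in the rings $T_k$ that is stable under pull-back and fibre integration. We shall compare three families of relations.

The first consists of a single element, the \emph{Pfaffian}
\[
\Pf=\sum_{\substack{\text{perfect matchings}\\ \text{of }\{1,\dots,2g+2\}}}\ \prod_{\text{pairs }\{i,j\}}\Omega_{ij}\ \in T_{2g+2},
\qquad\text{where}\quad
\Omega_{ij}=\Delta_{ij}-\frac{\psi_i+\psi_j}{\kappa_0}+\frac{\kappa_1}{\kappa_0^2}.
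\]
It expresses the fact that $V$ has dimension $2g$. We denote by $I=(I_k)_{k\geq0}$ the tautological ideal generated by $\Pf$.

The other two are built from the series
\[
\sA(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}t^i,\qquad
\sB(t)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}\frac{6i+1}{6i-1}t^i .
\]
Take variables $p_j$ for $j\geq 1$, $j\not\equiv 2 \bmod 3$, and set
\[
\Psi(t,p)=(1+tp_3+t^2p_6+\cdots)\,\sA(t)+(p_1+tp_4+t^2p_7+\cdots)\,\sB(t).
\]
Let $\gamma$ be obtained from $\log\Psi$ by replacing $t^r$ with $\kappa_rt^r$. For a partition $\sigma$ let $\FZ_{r,\sigma}\in T_0$ be the coefficient of $t^rp^\sigma$ in $\exp(-\gamma)$. The \emph{Faber--Zagier relations} \cite{PP} are the elements
\[
\FZ_{r,\sigma}\qquad\text{with}\quad 3r-g-1-|\sigma|\in\{0,2,4,\dots\}.
\]
Next put $\sC_1=-\sB/\sA$ and $\sC_{j+1}=\frac12\left(3-2j-3t\frac{d}{dt}\right)\sC_j$. For a power series $\sum a_r\psi^r$ write $\{\sum a_r\psi^r\}=\sum a_r\kappa_r$. Let $\Pix_{k,r}\in T_k$ be the part of degree $r$ of
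\[
\exp\left(-\left\{\log \sA\left(-\tfrac{\psi}{576}\right)\right\}\right)\sum_{\mathcal P}\prod_{D\in\mathcal P}\Delta_D\,\sC_{|D|}\left(-\tfrac{\psi_D}{576}\right).
\]
Here $\mathcal P$ runs over the set partitions of $\{1,\dots,k\}$, $\Delta_D$ is the small diagonal of the block $D$, and $\psi_D=\psi_i$ for any $i\in D$. \emph{Pixton's relations} are the elements
\[
\Pix_{k,r}\qquad\text{with}\quad 3r-g-1-k\in\{0,2,4,\dots\}.
\]
Up to normalisation this is the form that the relations of \cite{PPZ} take on powers of the universal curve, see \cite{PTY}.

\begin{thm}\label{thm:ideal}
Let $g\geq 2$.
\begin{enumerate}[(i)]
\item Pixton's relations generate the tautological ideal $I$.
\item The Faber--Zagier relations generate the ideal $I_0\subset\Q[\kappa_1,\kappa_2,\dots]$.
\end{enumerate}
\end{thm}

Together with invariant theory this describes $A_g$ in all weights.

\begin{thm}\label{thm:algebra}
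For all $g\geq2$ and $k\geq 0$ there is an isomorphism of rings
\[
T_k/I_k\cong\left(A_g\otimes H^{\otimes k}\right)^{\Sp},
\]
where the right-hand side is multiplied using the Frobenius algebra $A_g\otimes H$. In particular $A_g^{\Sp}$ is the quotient of $\Q[\kappa_1,\kappa_2,\dots]$ by the Faber--Zagier relations.
\end{thm}

Now let $E\to B$ be an oriented fibration with fibre $W_g$, and let $E^k$ be its $k$-th fibre power. There is a ring homomorphism
\begin{equation}\label{equ:taut}
T_k\to H^\bullet(E^k;\Q),
\end{equation}
which multiplies degrees by $2m$. It sends $-\psi$ to the fibrewise Euler class and $\kappa_r$ to the fibre integral of $\psi^{r+1}$. For a smooth bundle these are the Euler class of the vertical tangent bundle and the Miller--Morita--Mumford classes. The Faber--Zagier conjecture and Pixton's extension of it predict the kernel of \eqref{equ:taut} for the universal family of surfaces, see \cite{Pa}. We prove this prediction in all other dimensions $2m\equiv 2\bmod 4$.

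\begin{thm}\label{thm:main}
Let $g\geq 2$ and $k\geq0$.
\begin{enumerate}[(i)]
\item For every odd $m\geq1$ and every oriented fibration with fibre $W_g$, the map \eqref{equ:taut} vanishes on $I_k$.
\item For odd $m\geq 3$ and the universal fibration over $B\hAut^+(W_g)$, the kernel of \eqref{equ:taut} equals $I_k$. In particular, the ideal of relations between the classes $\kappa_r\in H^{2mr}(B\hAut^+(W_g);\Q)$ is generated by the Faber--Zagier relations.
\end{enumerate}
\end{thm}

For $m=1$, part (i) and Theorem \ref{thm:ideal} give a topological proof of the Faber--Zagier relations in $H^\bullet(\mathcal M_g;\Q)$. They also show that these relations hold for smooth $W_g$-bundles for all odd $m$.

Faber \cite{Fa} conjectured that the tautological ring of $\mathcal M_g$ is Gorenstein with socle in degree $g-2$, and proved that its part of degree $g-2$ is nonzero in cohomology. His computer calculations, reported in \cite{PP}, show that the quotient of $T_0$ by the Faber--Zagier relations has this Gorenstein property for $g\leq 23$ and does not have it for $g=24$. With this input Theorem \ref{thm:main} has the following consequence.

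\begin{cor}
For odd $m\geq3$, the ring generated by the classes $\kappa_r$ in $H^\bullet(B\hAut^+(W_g);\Q)$ is independent of $m$ and surjects onto the tautological subring of $H^\bullet(\mathcal M_g;\Q)$. This map is an isomorphism for $g\leq 23$. For $g=24$ the analogue of Faber's Gorenstein conjecture is false for every odd $m\geq 3$.
\end{cor}

The relations $I$ go back to Morita \cite{Mo1,Mo2}. They were developed by Randal-Williams \cite{RW} and Yin \cite{Yin} for curves, and by Grigoriev \cite{Gr} for smooth bundles in higher dimensions. The description of tautological classes by graphs and symplectic invariants is due to Kawazumi and Morita \cite{KM}, and tautological rings of fibrations were studied by Prigge \cite{Pr}. That relations of Pfaffian type follow from Pixton's is known in substance from Clader and Janda \cite{CJ}. The converse is the main point of Theorem \ref{thm:ideal}. It was suggested by the calculations in \cite{RW,Yin} and is, on fibre powers, the derivation of Pixton's relations from the Jacobian asked for in \cite{Pa}. To our knowledge it has not been proved before. It shows that the expectation of Morita and Yin that invariant theory accounts for all relations on $\mathcal M_g$ is equivalent to the Faber--Zagier conjecture.

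The proof compares two sums over graphs. One of them has no pole along the discriminant of a potential, modulo $I$, and the other is an Airy integral. We show that they differ by a total derivative and take residues. The principle that Pixton's relations come from poles along a discriminant is due to Janda \cite{Ja}. The comparison is modelled on the abelian case of the localisation formulas of Witten \cite{Wi} and Teleman--Woodward \cite{TW}. We use none of these results in the proof.

Two cases remain open. We do not prove part (ii) of Theorem \ref{thm:main} for $m=1$, and we do not decide whether smooth bundles with $m\geq 3$ satisfy further relations.

\section{Notation and preliminaries}

\subsection{Notation}
Vector spaces are taken over $\Q$. In sections \ref{sec:series} and \ref{sec:proof ideal} we tacitly extend scalars to $\R$, which does not affect whether a rational vector lies in a rational subspace. The Koszul sign rule applies throughout, so that the pairing and the diagonal of $V$ are graded symmetric. The part of degree $r$ of a series $Z$ in the rings $T_k$ is written $[Z]_r$. We put
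\[
\cV=\{(a,b)\in\mathbb Z_{\geq0}^2\mid 2a+b\geq 3\}.
\]

\subsection{Fundamental theorems of invariant theory for the symplectic group}
A perfect matching of $\{1,\dots,N\}$ defines an invariant in $V^{\otimes N}$, by placing a copy of the diagonal of $V$ on each pair. The following is the multilinear form of \cite[\S 6]{DCP}.

\begin{thm}\label{thm:invariants}
The matchings span $(V^{\otimes N})^{\Sp}$. The linear relations between them are spanned by the following sums: choose $2g+2$ of the points, fix a matching of the other points, and sum over all matchings of the chosen ones.
\end{thm}

\subsection{Laplace integrals near a fold}\label{sec:laplace}
An \emph{action} is a formal series $f=\sum_{a\geq0}\psi^af_a(x)$ whose coefficients are real analytic near $x=0$. For $u$ near $0$ we write
\[
\lambda=f_0'(u),\qquad s=f_0''(u),\qquad c_{ab}=f_a^{(b)}(u)/b!\, .
\]
If $s>0$, let $\cL(u)\in\R[[\psi]]$ be the asymptotic expansion for $\psi\to0^-$ of
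\[
\frac1{\sqrt{2\pi|\psi|}}\int \exp\left(\frac{f(x)-f_0(u)-\lambda(x-u)}{\psi}\right)dx .
\]
The integral is over a small neighbourhood of $u$, and the amplitude $\exp(f_1+\psi f_2+\cdots)$ is expanded in $\psi$. By Laplace's method
\begin{equation}\label{equ:laplace}
\cL=s^{-1/2}e^{c_{10}}\ \E\Big[\exp\Big(\psi^{-1}\sum_{(a,b)\in\cV}c_{ab}\psi^az^b\Big)\Big],
\end{equation}
where $z$ is a Gaussian variable of mean zero and variance $-\psi/s$. We say that $f$ has a \emph{fold} if $f_0'(0)=f_0''(0)=0$ and $f_0'''(0)>0$.

\begin{lemma}\label{lem:airy}
Let $f$ have a fold. There are an analytic coordinate $v=v(u)$ with $v(0)=0$ and $v'(0)>0$, and series $P=\sum P_i\psi^i$ and $Q=\sum Q_i\psi^i$, such that $\lambda$, $P_i$ and $Q_i$ are analytic functions of $v^2$, $P_0(0)>0$, and for small $u>0$
\[
\cL=(2v)^{-1/2}\big(P\,\sA(t)-vQ\,\sB(t)\big),\qquad t=-\frac{\psi}{576v^3}.
\]
If $f=x^3/3+\psi\log(P+xQ)$ with $P,Q\in\R[[\psi]]$ and $P_0>0$, this holds with $v=u$ and the given $P,Q$.
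\end{lemma}
\begin{proof}
By the normal form of Chester, Friedman and Ursell \cite{CFU} there are analytic functions $y(x,\lambda)$, $\mu(\lambda)$ and $c(\lambda)$, with $y(0,0)=\mu(0)=0$ and $\partial_xy>0$, such that
\[
f_0(x)-\lambda x=y^3/3-\mu y+c .
\]
Applying $\partial_x\partial_\lambda$ at the origin gives $\mu'(0)>0$. The minimum $x=u$ corresponds to $y=v:=\sqrt\mu$. Since $\lambda$ vanishes to second order in $u$, the function $v$ is an analytic coordinate, and $\lambda$ is analytic in $v^2$.

Change variables from $x$ to $y$ and divide the resulting amplitude by $y^2-\mu$. The remainder is linear in $y$, with coefficients analytic in $\mu$. Integration by parts replaces a term $(y^2-\mu)b$ by $-\psi\,\partial_yb$. Iterating, we may replace the amplitude by $P+yQ$, and $P_0(0)>0$ because the amplitude is positive at the origin. In the special case of the lemma none of these steps is needed.

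Finally put $y=v+z$, so that the phase is $vz^2+z^3/3$ up to a constant. For the variance $-\psi/2v$ we have
\[
\E\big[e^{z^3/3\psi}\big]=\sum_{i\geq0}\frac{(6i-1)!!}{(2i)!\,(3\psi)^{2i}}\Big(-\frac{\psi}{2v}\Big)^{3i}=\sA(t).
\]
Inserting a factor $z$ multiplies the $i$-th term by $-12iv/(6i-1)$. Hence $\E[(v+z)e^{z^3/3\psi}]=-v\sB(t)$.
\end{proof}

\section{Graphs and tautological rings}

\subsection{The rings $T_k$}\label{sec:T}
For a finite set $L$ of \emph{points}, let $T(L)$ be spanned by the diffeomorphism classes of compact oriented surfaces with boundary circles labelled by $L$. A sphere component is replaced by the factor $0$, and a torus component by the factor $2-2g$. A surface $\Sigma$ has degree $(|L|-\chi(\Sigma))/2$. Two surfaces are multiplied by attaching a pair of pants for each label. Pull-back along an injection adds discs, and the fibre integral $\int_i$ closes the $i$-th circle with a disc. We write $T_k=T(\{1,\dots,k\})$.

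Let $\Delta_D$ be the connected surface of genus zero with boundary $D\subset L$, with discs on the other circles, and write $\Delta_{ij}=\Delta_{\{i,j\}}$. Let $\Delta_{ii}=-\psi_i$ be the one-holed torus, and let $\kappa_r=\int\psi^{r+1}$. By the classification of surfaces $T_0=\Q[\kappa_1,\kappa_2,\dots]$, and $T(L)$ is a free $T_0$-module on the monomials $\prod_{D\in\mathcal P}\Delta_D\psi_D^{a_D}$. The operation $z\mapsto\int_j\Delta_{ij}z$ substitutes the point $i$ for the point $j$.

We shall use the following \emph{graph rule}. Given a graph, take the product of the classes $\Delta_{ij}$ over its edges and integrate over some of the vertices, called internal. The result is a product over the connected components. A component with $h$ loops and set of external vertices $D$ contributes $\Delta_D(-\psi_D)^h$ if $D\neq\emptyset$, and $\int(-\psi)^h$ otherwise.

Let $C$ be a commutative Frobenius algebra in a $\Q$-linear symmetric monoidal category, with trace of even degree, with $\int 1=0$, and of dimension $2-2g$. Evaluating surfaces in $C$ gives ring maps from $T_k$ to the graded ring of elements of $C^{\otimes k}$, compatible with pull-back and integration, see \cite{Ko}. The class $\Delta_{12}$ goes to the diagonal of $C$.

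\subsection{Wick sums}
Put $o=\psi/\kappa_0-\kappa_1/(2\kappa_0^2)$, so that $\int o=1$, $\int o^2=0$ and
\begin{equation}\label{equ:Delta}
\Delta_{ij}=\Omega_{ij}+o_i+o_j .
\end{equation}
It follows that
\begin{equation}\label{equ:Omega}
\int_j\Omega_{ij}=\int_j\Omega_{ij}\psi_j=0,\qquad \int_j\Omega_{ij}\Omega_{jl}=\Omega_{il},\qquad \int_i\Omega_{ii}=-2g .
\end{equation}

Attach to each point $i$ two commuting symbols $\xi_i$ and $\eta_i$. For points $i_1,\dots,i_N$, not necessarily distinct, let
\[
\langle\xi_{i_1}\cdots\xi_{i_N}\rangle=\sum_{\text{matchings}}\ \prod_{\text{pairs }\{a,b\}}\Omega_{i_ai_b},
\qquad
\langle\eta_{i_1}\cdots\eta_{i_N}\rangle=\sum_{\text{matchings}}\ \prod_{\text{pairs }\{a,b\}}\Delta_{i_ai_b}.
\]
We call the factors \emph{legs} and the pairs \emph{edges}. We write $\langle-\rangle_s$ if each edge carries an additional factor $1/s$. The brackets are linear over the rings $T(L)$ and commute with integration. Let
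\[
\kappa_{a,b}=\int\psi^a\xi^b ,
\]
where each factor of this kind is integrated over a point of its own. A leg has degree $\frac12$, so $\kappa_{a,b}$ has degree $a+\frac b2-1$. This is positive exactly for $(a,b)\in\cV$. We have $\kappa_{0,0}=0$ and $\kappa_{1,0}=\kappa_0$.

\begin{lemma}\label{lem:bivalent}
Let $M$ be a product of factors $\xi_i$ and $\kappa_{a,b}$. Then $\langle\kappa_{0,1}M\rangle=\langle\kappa_{1,1}M\rangle=0$. If $M$ has $2e$ legs, then $\langle\kappa_{0,2}M\rangle=2(e-g)\langle M\rangle$. As power series in $c$,
\[
s^g\big\langle e^{-c\kappa_{0,2}/2}M\big\rangle_s=(s+c)^g\langle M\rangle_{s+c}.
\]
\end{lemma}
\begin{proof}
The first claim follows from \eqref{equ:Omega}. The two legs of $\kappa_{0,2}$ are either matched with each other, which gives $-2g$, or they subdivide one of the $e$ edges of a matching of $M$ in one of two ways. This gives the second claim. Iterating it,
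\[
\big\langle e^{-c\kappa_{0,2}/2}M\big\rangle_s=\sum_{j\geq0}\frac{(e-g)\cdots(e-g+j-1)}{j!}\Big(-\frac cs\Big)^j\langle M\rangle_s=\Big(1+\frac cs\Big)^{g-e}s^{-e}\langle M\rangle. \qedhere
\]
\end{proof}

\subsection{The Pfaffian ideal}
In this notation $\Pf=\langle\xi_1\cdots\xi_{2g+2}\rangle$. The ideal $I_k$ is spanned by the elements obtained by pulling back $\Pf$, multiplying by a monomial, and integrating over all but $k$ points.

\begin{lemma}\label{lem:pfaffian}
\begin{enumerate}[(i)]
\item If $M$ is a product of factors $\xi_1,\dots,\xi_k$ and $\kappa_{a,b}$ with more than $2g$ legs, then $\langle M\rangle\in I_k$.
\item The ideal $I_0$ is generated by the elements $\langle\prod_j\kappa_{a_j,b_j}\rangle$ with all $(a_j,b_j)\in\cV$ and $\sum_j b_j=2g+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $2e\geq 2g+2$ distinct points, the sum over all matchings is a positive multiple of the sum, over all subsets of size $2g+2$, of the Pfaffian of the subset times the sum over the matchings of its complement. So it lies in $I$. Identifying points, multiplying by classes $\psi$ and integrating gives (i).

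For (ii), multiply a pull-back of $\Pf$ by $\prod_D\Delta_D\psi_D^{a_D}$ and integrate over all points. The result is $\langle\prod_D\kappa_{a_D,b_D}\rangle$ with $\sum b_D=2g+2$. A factor $\kappa_{1,0}$ is a constant. A factor $\kappa_{0,0}$, $\kappa_{0,1}$ or $\kappa_{0,2}$ makes the bracket vanish, in the last case by Lemma \ref{lem:bivalent} with $e=g$.
\end{proof}

\section{Two generating series}\label{sec:series}

\subsection{Definition}
Let $f$ be an action with $f_0''\neq0$, and let $F(x_1,\dots,x_k)$ be a polynomial with coefficients in $T_k$. With the notation of section \ref{sec:laplace} define
\begin{align*}
\Phi(f,F;u)&=e^{-\kappa_0c_{10}}\,s^{g}\,\Big\langle F(u+\xi_1,\dots,u+\xi_k)\exp\Big(-\sum_{(a,b)\in\cV}c_{ab}\int\psi^a\xi^b\Big)\Big\rangle_s,\\
Z(f,F;u)&=e^{-\kappa_0c_{10}}\,s^{g-1}\Big\langle F(u+\eta_1,\dots,u+\eta_k)\exp\Big(-\sum_{(a,b)\in\cV}c_{ab}\int\psi^a\eta^b\Big)\Big\rangle_s .
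\end{align*}
In each degree of $T_k$ these are finite sums, and hence meromorphic functions of $u$. A term of $\Phi$ with $e$ edges carries the factor $s^{g-e}$. So Lemma \ref{lem:pfaffian}(i) says that
\begin{equation}\label{equ:regular}
\text{the image of $\Phi(f,F;u)$ in $T_k/I_k$ has no poles in $u$.}
\end{equation}

\subsection{Comparison of the two series}
For a parameter $\beta$ put
\[
f^\beta(x)=f(x+\beta\psi/\kappa_0),\qquad F^\beta=F(x_1+\beta\psi_1/\kappa_0,\dots,x_k+\beta\psi_k/\kappa_0).
\]
Then $f^\beta$ is an action with $f_0^\beta=f_0$ and $f_1^\beta=f_1+\beta f_0'/\kappa_0$. We can therefore write
\[
\Phi(f^\beta,F^\beta;u)=e^{-\beta f_0'(u)}\sum_{j\geq0}\beta^j\,\Phi^{(j)}(u),
\]
where the sum is finite in each degree and $\Phi^{(0)}=\Phi(f,F;u)$. By \eqref{equ:regular}, none of the $\Phi^{(j)}$ has a pole modulo $I_k$.

\begin{prop}\label{prop:comparison}
With $\partial_\lambda=s^{-1}\partial_u$ we have
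\[
Z(f,F;u)=\sum_{j\geq0}\partial_\lambda^{\,j}\Big(\frac{\Phi^{(j)}(u)}{s}\Big).
\]
\end{prop}
\begin{proof}
We check this at a point where $s\neq0$, which we translate to $u=0$. Both sides are unchanged if an affine function is added to $f_0$, and they acquire the same factor if a constant is added to $f_1$. So we may assume that $c_{00}=c_{01}=c_{10}=0$. From now on $s=f_0''(0)$. With $w(x)=f(x)-sx^2/2$ we have
\[
Z=s^{g-1}\big\langle F(\eta)\,e^{-\int w(\eta)}\big\rangle_s .
\]

\emph{Step 1: splitting the field.} Let $\alpha,\beta$ be formal Gaussian variables, independent of $\xi$, with
\[
\E[\alpha\beta]=\frac1s,\qquad \E[\alpha^2]=-\frac{\kappa_1}{\kappa_0^2s},\qquad \E[\beta^2]=0 .
\]
By the definition of $\Omega_{ij}$, the field $\xi+\alpha+\beta\psi/\kappa_0$ has covariance $\Delta_{ij}/s$. By Wick's theorem we may substitute it for $\eta$. Let $\E_0$ be the functional with $\E_0[\alpha^i\beta^j]=\delta_{ij}\,j!\,s^{-j}$. Then
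\[
\E[G]=\E_0\big[e^{-s\kappa_1\beta^2/2\kappa_0^2}\,G\big],
\]
as one checks on the generating function $G=e^{a\alpha+b\beta}$.

All expressions below are power series in $\alpha$ and $\beta$ with coefficients in the degree completion of $T_k$. If $\alpha$ and $\beta$ are given degrees $\frac12$ and $-\frac12$, then each term $\int\psi^a\eta^b$ of $\int w(\eta)$ remains homogeneous of positive degree. Hence $\E_0$ produces finite sums in each degree.

\emph{Step 2: summing the bivalent vertices.} By Lemma \ref{lem:bivalent} we may omit $\kappa_{0,1}$ and $\kappa_{1,1}$ inside brackets. Then
\[
\frac s2\int\eta^2=\frac s2\kappa_{0,2}+s\alpha\beta+\frac{s\kappa_1\beta^2}{2\kappa_0^2},
\qquad
\int f(\eta)=\kappa_0f_1^\beta(\alpha)+\frac{f_0''(\alpha)}2\kappa_{0,2}+\sum_{(a,b)\in\cV}c^\beta_{ab}\,\kappa_{a,b},
\]
where the $c^\beta_{ab}$ are the Taylor coefficients of $f^\beta$ at $\alpha$. Also $F(\eta)=F^\beta(\alpha+\xi)$. The two factors involving $\kappa_1\beta^2$ cancel. Applying Lemma \ref{lem:bivalent} with $c=f_0''(\alpha)-s$ we obtain
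\[
sZ=\E_0\big[e^{s\alpha\beta}\,\Phi(f^\beta,F^\beta;\alpha)\big]=\sum_{j\geq 0}\E_0\big[\beta^j\,\Phi^{(j)}(\alpha)\,e^{-\beta h(\alpha)}\big],
\]
where $h(\alpha)=f_0'(\alpha)-s\alpha=O(\alpha^2)$.

\emph{Step 3: Lagrange inversion.} For a power series $G(\alpha)$ we have $\E_0[\beta^jG]=j!\,s\Res_{\alpha=0}G\,(s\alpha)^{-j-1}d\alpha$. Therefore
\[
\E_0\big[\beta^jGe^{-\beta h}\big]
=s\Res_{\alpha=0}\sum_{n\geq0}\frac{(j+n)!}{n!}\frac{G\,(-h)^n}{(s\alpha)^{j+n+1}}\,d\alpha
=j!\,s\Res_{\alpha=0}\frac{G\,d\alpha}{f_0'(\alpha)^{j+1}} .
\]
In the local coordinate $\lambda=f_0'(\alpha)$ the last expression is the value of $s\,\partial_\lambda^j(G/f_0'')$ at $\alpha=0$. Taking $G=\Phi^{(j)}$ proves the proposition.
\end{proof}

\begin{cor}\label{cor:residue}
Let $f$ have a fold. For all $r,l\geq0$,
\[
\Res_{u=0}\lambda^l\,[Z]_r\,d\lambda\in I_k
\qquad\text{and}\qquad
\Res_{u=0}[Z]_r\,d\lambda=\Res_{u=0}[\Phi]_r\,du .
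\]
\end{cor}
\begin{proof}
Exact forms have no residue, and $d\lambda=s\,du$. Integrating by parts in Proposition \ref{prop:comparison} gives
\[
\Res_{u=0}\lambda^lZ\,d\lambda=\sum_{j\geq 0}(-1)^j\Res_{u=0}\big(\partial_\lambda^j\lambda^l\big)\,\Phi^{(j)}\,du .
\]
Modulo $I_k$ the forms on the right have no pole. For $l=0$ only the term $j=0$ occurs.
\end{proof}

\subsection{Evaluation of $Z$}
\begin{lemma}\label{lem:Z}
\begin{enumerate}[(i)]
\item For $k=0$, $F=1$ and $s>0$ we have $Z=\exp(-\{\log\cL\})$.
\item For $f=x^3/3$ and $F=x_1\cdots x_k$ we have $[Z]_r=2^{g-1}u^{g-1+k-3r}\,\Pix_{k,r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The logarithms of the bracket in $Z$ and of the expectation in \eqref{equ:laplace} are sums over the same connected graphs, with the same symmetry factors. In both, an edge contributes $1/s$ and a vertex of type $(a,b)$ contributes $-b!\,c_{ab}\psi^a$. Let a graph have $e$ edges, $n$ vertices and $h=e-n+1$ loops. In \eqref{equ:laplace} it has the further factor $(-\psi)^{e-n}$. In $Z$, by the graph rule, it has the further factor $(-\psi)^h$ and is then integrated. So the first logarithm is obtained from the second by applying $\int(-\psi)\cdot{}=-\{\,\cdot\,\}$. The prefactors agree because $\exp(-\{\log(s^{-1/2}e^{c_{10}})\})=s^{g-1}e^{-\kappa_0c_{10}}$.

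(ii) It suffices to take $u>0$. Here $\lambda=u^2$ and $s=2u$, and we put $t=-\psi/576u^3$. By (i) and Lemma \ref{lem:airy}, the prefactor and the components without external vertices contribute $(2u)^{g-1}\exp(-\{\log\sA(t)\})$. A component with set of external vertices $D$ contributes $\Delta_DY_{|D|}(\psi_D)$, where $Y_j$ is the sum over the connected graphs with $j$ external vertices, each with the factor $(-\psi)^h$.

Consider the normalised Laplace integral with density proportional to $e^{(x^3/3-\lambda x)/\psi}$. The $j$-th cumulant of $x$ is the sum over the same graphs, but with the factor $(-\psi)^{h+j-1}$. Each cumulant arises from the previous one by applying $-\psi\partial_\lambda$, and the first one is $-u\sB(t)/\sA(t)$ by the proof of Lemma \ref{lem:airy}. Since $\partial_\lambda=\frac1{2u}\partial_u$, we get
\[
Y_j=\partial_\lambda^{j-1}\big(u\,\sC_1(t)\big)=u^{3-2j}\,\sC_j(t).
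\]
As $\Delta_D$ has degree $|D|-1$, the part of degree $n$ of $\Delta_DY_{|D|}$ carries the power $u^{|D|-3n}$. Multiplying over the components gives the claim.
\end{proof}

\begin{ex}
For $f=x^3/3$ and $k=0$ one computes $\langle\kappa_{0,3}^2\rangle=6\,\frac{2g+1}{2g-2}\,\kappa_1$, and so $[\Phi]_1=\frac{2g+1}{6g-6}s^{g-3}\kappa_1$. On the other hand $[Z]_1=\frac56s^{g-4}\kappa_1$. For $g=2$ both residues in the second formula of Corollary \ref{cor:residue} equal $\frac5{12}\kappa_1$. This is the relation $\kappa_1=0$ in genus two.
\end{ex}

\section{Residues and proof of Theorem \ref{thm:ideal}}\label{sec:proof ideal}

\subsection{Proof of part (i) of Theorem \ref{thm:ideal}}
Let $3r=g+1+k+2l$ with $l\geq0$. Take $f=x^3/3$ and $F=x_1\cdots x_k$. By Lemma \ref{lem:Z}(ii),
\[
\lambda^l\,[Z]_r\,d\lambda=2^g\,\Pix_{k,r}\,\frac{du}u .
\]
Hence $\Pix_{k,r}\in I_k$ by Corollary \ref{cor:residue}.

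Conversely, $\Pix_{2g+2,g+1}$ is one of Pixton's relations. Apply to it, at each of the $2g+2$ points, the operator $z(i)\mapsto\int_j\Omega_{ij}z(j)$. These operators preserve every tautological ideal. By \eqref{equ:Omega} they kill each monomial that has a block of size one with $\psi$-exponent $0$ or $1$. In any other monomial each block $D$ has degree at least $|D|/2$, with equality only for a block $\Delta_{ij}$ of size two without $\psi$. The total degree is $g+1$, so only the perfect matchings survive. Each has coefficient $\sC_2(0)^{g+1}=2^{-g-1}$, and the operators turn $\Delta_{ij}$ into $\Omega_{ij}$. The result is $2^{-g-1}\Pf$. \qed

\subsection{Proof of part (ii) of Theorem \ref{thm:ideal}}
Let $J\subset T_0$ be the ideal generated by the Faber--Zagier relations. Take $k=0$, $F=1$, and an action $f$ with a fold. In the notation of Lemma \ref{lem:airy} we have $\cL=(2v)^{-1/2}P_0\,\Psi(t,p)$ with
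\[
p_{3i}=(-576v^3)^i\,\frac{P_i}{P_0}\quad(i\geq1),\qquad p_{3i+1}=-v\,(-576v^3)^i\,\frac{Q_i}{P_0}\quad(i\geq0).
\]
Lemma \ref{lem:Z}(i) now gives
\begin{equation}\label{equ:ZFZ}
[Z]_r=(2v)^{g-1}P_0^{-\kappa_0}(-576v^3)^{-r}\sum_\sigma\FZ_{r,\sigma}\,p^\sigma .
\end{equation}
The sum over $\sigma$ is a polynomial in the $p_j$ and $(1-p_1)^{-1}$. Thus both sides are meromorphic near $u=0$, and the identity, which we derived for small $u>0$, holds for their Laurent series. The monomial $p^\sigma$ is $v^{|\sigma|}$ times an analytic function of $v^2$, and $d\lambda$ is $v\,dv$ times such a function. Therefore
\begin{equation}\label{equ:parity}
[Z]_r\,d\lambda=\sum_\sigma\FZ_{r,\sigma}\,v^{g-3r+|\sigma|}\,h_\sigma(v^2)\,dv
\end{equation}
with analytic functions $h_\sigma$.

\emph{The inclusion $J\subset I_0$.} Take $f=x^3/3+\psi\log(P+xQ)$ with $P,Q\in\R[[\psi]]$ and $P_0=1$. Then $\lambda=v^2$ and $p_j=v^j\bar p_j$, where the $\bar p_j$ are arbitrary real numbers. By \eqref{equ:ZFZ},
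\[
\Res_{u=0}\lambda^l\,[Z]_r\,d\lambda=2^g(-576)^{-r}\sum_{|\sigma|=3r-g-1-2l}\FZ_{r,\sigma}\,\bar p^{\,\sigma}.
\]
By Corollary \ref{cor:residue} this lies in $I_0$ for all $l\geq 0$ and all values of the $\bar p_j$. So every Faber--Zagier relation lies in $I_0$.

\emph{The inclusion $I_0\subset J$.} A summand of \eqref{equ:parity} can have a residue only if $3r-g-1-|\sigma|$ is even and non-negative. Together with Corollary \ref{cor:residue} this shows that
\[
\Res_{u=0}[\Phi]_r\,du\in J\qquad\text{for every action with a fold.}
\]
Replace $f_1$ by $f_1+\tau x$. This changes only $c_{10}$ and $c_{11}$, and $\Phi$ does not depend on $c_{11}$ by Lemma \ref{lem:bivalent}. So $\Phi$ is multiplied by $e^{-\kappa_0\tau u}$. Since $\tau$ is arbitrary and $\kappa_0\neq0$, the whole polar part of $[\Phi]_r$ at $u=0$ lies in $J$.

Modulo $J$ write
\[
e^{\kappa_0c_{10}}[\Phi]_r=\sum_e s^{g-e}\,\phi_e(c),
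\]
where $\phi_e$ is a polynomial in the $c_{ab}$, $(a,b)\in\cV$, with coefficients in $T_0/J$. Suppose that $\phi_e\neq0$ for some $e>g$, and take $e$ maximal. Choose real numbers $c_{ab}$, almost all zero, with $c_{03}>0$ and $\phi_e(c)\neq0$. The action $f=\sum_{\cV} c_{ab}\psi^ax^b$ has a fold. For this action $[\Phi]_r$ has a pole of order $e-g$ modulo $J$, which is a contradiction.

Hence $\phi_{g+1}=0$ for every $r$. The coefficients of these polynomials are nonzero multiples of the generators of $I_0$ in Lemma \ref{lem:pfaffian}(ii). So $I_0\subset J$. \qed

\section{The algebra $A_g$ and proof of Theorem \ref{thm:algebra}}

Let $C=A_g\otimes H$. It is a commutative Frobenius algebra over $A_g$ with $\int1=0$ and graded dimension $2-2g$. By section \ref{sec:T} we obtain ring maps
\[
\iota:T_k\to\left(A_g\otimes H^{\otimes k}\right)^{\Sp}.
\]
The third relation in \eqref{equ:Ag} says that $\psi\in A_g1\oplus A_g\omega$. Since $\int\psi=\kappa_0$, $\int\omega=1$ and $\int\omega^2=0$, it follows that $\iota(o)=\omega$. By \eqref{equ:Delta}, $\iota(\Omega_{12})$ is the diagonal of $V$. Theorem \ref{thm:invariants} then gives $\iota(\Pf)=0$, and hence $\iota(I_k)=0$.

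\subsection{Surjectivity}
Let $\tilde A$ be the free graded commutative algebra on the $S_{abc}$. By Theorem \ref{thm:invariants}, the invariants of $\tilde A\otimes H^{\otimes k}$ are spanned by \emph{diagrams}. A diagram has internal vertices with three slots, one for each factor $S_{abc}$, and $k$ numbered external vertices with one slot. Each slot is labelled by $1$, or is labelled by $\omega$, or is joined to another slot by the diagonal of $V$.

To a diagram we associate an element of $T_k$ as follows. Regard the vertices as points. Take a factor $o_i$ for each label $\omega$ at the vertex $i$, and a factor $\Omega_{ij}$ for each pair of joined slots at the vertices $i$ and $j$. Then integrate over the internal vertices. The map $\iota$ sends this element to the class of the diagram in $A_g\otimes H^{\otimes k}$. The group $\Sp$ is reductive, so every invariant of $A_g\otimes H^{\otimes k}$ lifts to $\tilde A\otimes H^{\otimes k}$. Hence $\iota$ is surjective.

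\subsection{Injectivity}
By Theorem \ref{thm:invariants}, the linear relations between isomorphism classes of diagrams are spanned by the sums over all matchings of $2g+2$ slots. The rule above sends such a sum into $I_k$. So it defines a linear map
\[
\rho:\big(\tilde A\otimes H^{\otimes k}\big)^{\Sp}\to T_k/I_k .
\]
We claim that $\rho$ vanishes on the invariants in the ideal generated by \eqref{equ:Ag}. These are spanned by the diagrams in which one of the three relations has been inserted, with its inputs treated as slots. By \eqref{equ:Delta}, an edge that carries the full diagonal of $H$ is evaluated as $\Delta_{ij}$. We check the relations in turn.
\begin{itemize}
\item A vertex $S_{1ab}$ has the same value as the pairing $(a,b)$. This follows from \eqref{equ:Omega} and from $\int1=0$, $\int o=1$ and $\int o^2=0$.
\item Two vertices joined by $\Delta_{ij}$ have the same value as a single vertex with four slots, which is symmetric in these slots.
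\item The third relation produces a factor $\int_j\Delta_{jj}\Omega_{ij}=-\int_j\psi_j\Omega_{ij}=0$.
\end{itemize}
So $\rho$ descends to $(A_g\otimes H^{\otimes k})^{\Sp}$.

Every surface arises by the graph rule from a graph with trivalent internal vertices and univalent external vertices, where some slots may be left with the label $1$. Its image under $\iota$ is represented by this graph with the diagonal of $H$ on each edge. By \eqref{equ:Delta} and the graph rule, $\rho$ returns the same surface. Thus $\rho\circ\iota$ is the projection $T_k\to T_k/I_k$, and the kernel of $\iota$ is $I_k$. The last statement of Theorem \ref{thm:algebra} now follows from Theorem \ref{thm:ideal}(ii). \qed

\section{Fibrations and proof of Theorem \ref{thm:main}}

\subsection{Tautological classes and proof of part (i)}
We work in the homotopy category of local systems of rational chain complexes on $B$. It is symmetric monoidal, and isomorphisms in it are detected on fibres. The fibrewise cochains of $E\to B$ form a commutative algebra $\cC$ in this category, and
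\[
H^j(E^k;\Q)=\Hom(\Q,\cC^{\otimes k}[j]).
\]
The orientation and the truncation onto top cohomology give a trace $\cC\to\Q[-2m]$. The resulting pairing is perfect, since it is so on each fibre. Thus $\cC$ is a commutative Frobenius algebra of dimension $\chi(W_g)=2-2g$, and $\int1=0$ for degree reasons. Section \ref{sec:T} now provides the maps \eqref{equ:taut}. The class $-\psi$ is the self-intersection of the fibrewise diagonal, which for a smooth bundle is the vertical Euler class.

By \eqref{equ:Omega}, the class $\Omega_{12}$ defines an idempotent endomorphism of $\cC$. On a fibre we have $o=\omega$, so there it is the projection onto $V$. Let $\epsilon$ be its $(2g+2)$-fold tensor power, composed with the symmetriser. This is an idempotent endomorphism of $\cC^{\otimes(2g+2)}$. On the cohomology of a fibre it projects onto the $(2g+2)$-th graded symmetric power of $V$. That power is zero, because $V$ is odd and has dimension $2g$. Hence $1-\epsilon$ is an isomorphism, and so $\epsilon=0$.

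The image of $\Pf$ is fixed by $\epsilon$ and therefore vanishes. The maps \eqref{equ:taut} commute with pull-back and integration, so they vanish on $I$. \qed

\subsection{Realisation of $A_g$ and proof of part (ii)}
Let $m\geq3$. The structure constants of the ring $H^\bullet(W_g)$ satisfy \eqref{equ:Ag}, so $A_g\neq0$. The algebra $A_g$ is generated by the $S_{abc}$ with $a,b,c\in V\oplus\Q\omega$, which have degrees $m$, $2m$, $3m$ and $4m$. It is therefore simply connected and of finite type. The algebra $C=A_g\otimes H$ is a free $A_g$-module, and $C\otimes_{A_g}\Q$ is the ring $H^\bullet(W_g)$.

Give $A_g$ and $C$ the zero differential, choose a relative Sullivan model for $A_g\to C$, and take its spatial realisation \cite[\S\S14, 17]{FHT}. We obtain a fibration $E\to B$ over a simply connected space, with $H^\bullet(B)=A_g$ and $H^\bullet(E)=C$. As $C$ is free over $A_g$, the fibre has the model $H^\bullet(W_g)$. The manifold $W_g$ is formal, so the fibre is its rationalisation $W_{g,\Q}$.

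The construction of the maps \eqref{equ:taut} applies to this fibration as well. By the Leray--Hirsch theorem $H^\bullet(E^k)=A_g\otimes H^{\otimes k}$. Fibre integration is $A_g$-linear, sends $\omega$ to $1$, and vanishes on $1$ and $V$ for degree reasons. So it is the trace of $C$, and the map \eqref{equ:taut} is $\iota$. Its kernel is $I_k$ by Theorem \ref{thm:algebra}.

Write $\hAut_1$ for the identity component of the monoid of self-equivalences. Since $B$ is simply connected, our fibration is pulled back from $B\hAut_1(W_{g,\Q})$. Since $W_g$ is a simply connected finite complex, the map $\hAut_1(W_g)\to\hAut_1(W_{g,\Q})$ is a rationalisation \cite[Theorem II.3.11]{HMR}. It follows that the fibre powers of the universal fibrations over $B\hAut_1(W_g)$ and over $B\hAut_1(W_{g,\Q})$ have the same rational cohomology, compatibly with \eqref{equ:taut}.

Suppose now that an element of $T_k$ vanishes for the universal fibration over $B\hAut^+(W_g)$. Then it vanishes over $B\hAut_1(W_g)$, hence over $B\hAut_1(W_{g,\Q})$, and hence over $B$. So it lies in $I_k$. The opposite inclusion is part (i), and the statement about the classes $\kappa_r$ follows from Theorem \ref{thm:ideal}(ii). \qed

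\end{document}
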